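\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}
\title{Ergodic dimers and Harnack curves of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Summary of results}

This paper is about the inverse problem for dimers on the hexagonal
lattice with weights that need not be periodic. Kenyon and Okounkov
\cite{KO} proved that all Harnack curves are spectral curves of periodic
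weights, and that the boundary points of the curve and the areas of the
holes of its amoeba can be chosen freely. The curve and the
\emph{surface tension} $\sigma$ determine each other \cite{KOS}, so their
theorem can be read as follows. Let $\sigma$ be a continuous convex
function on the triangle $\Delta$ of slopes, piecewise linear on
$\partial\Delta$, such that
\begin{equation}\label{main}
\det D^2\sigma=\pi^2+\nu\,,\qquad \nu\ge0\,.
\end{equation}
If $\nu$ consists of finitely many atoms, and the atoms and the boundary
break points are rational, then $\sigma$ comes from periodic weights.

We prove that $\nu$ may be \emph{any} measure with compact support in the
interior of $\Delta$, and that the break points may be arbitrary. Every
such $\sigma$ is exactly the surface tension of a stationary ergodic
field of weights, bounded away from $0$ and $\infty$, see
Theorem~\ref{t1}. It follows that the inequality
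$\det D^2\sigma\ge\pi^2$ is the only local restriction on a dimer surface
tension, see Theorem~\ref{t2}. For example, on a given compact set of
interior slopes, $\sigma$ can be any positive quadratic form whose Hessian
determinant is at least $\pi^2$. It can also have a crease, or corners
that are dense in a disc.

The results of \cite{KO} have been extended to all Newton polygons
\cite{GK,Ol} and made explicit by means of theta functions \cite{Fo,BCT}.
The same formulas, which go back to Krichever \cite{Kr}, give
quasi-periodic weights for any $M$-curve of finite genus, see
\cite{BCT,BBS}. In terms of \eqref{main}, this allows finitely many atoms
at arbitrary slopes. We know of no earlier result that realizes a
prescribed $\nu$ of infinite support. In one dimension, the analogous
problem for stationary, not necessarily ergodic, Jacobi matrices was
solved by Carmona and Kotani \cite{CK}.

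We approximate $\sigma$ by Harnack curves and choose the divisor from Haar
measure on the real Jacobian. The difficulty is that the limit could be a
mixture of phases, none of which has surface tension $\sigma$. To exclude
this we need estimates on theta functions that do not depend on the
genus. They come from Theorem~\ref{t3}, which is proved with Lorentzian
polynomials.

We expect that every continuous convex $\sigma$ with
$\det D^2\sigma\ge\pi^2$ is realized on the whole of $\Delta$ by ergodic
weights with integrable logarithms. This is not proved here. Our estimates
use an annulus near $\partial\Delta$ that is free of holes, and a general
$\sigma$ is obtained only on compact subsets of the interior.

\subsection{Acknowledgments}

Several ideas below are borrowed. The gluing of height functions in
Lemma~\ref{flat} follows \cite{CKP,Sh}. Proposition~\ref{osc} is an
oscillation theorem in the manner of \cite{GaK}. Proposition~\ref{comm}
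was suggested by the coupling of determinantal measures whose ranks differ
by one \cite{FM,Ly}. The bounds \eqref{ban} are from \cite{Ba}, and
\eqref{divcurl} is a form of the div-curl lemma of Murat and Tartar.

\section{Background}

\subsection{Weights and surface tension}

\subsubsection{}

White and black vertices are the points $n\in\Z^3$ with $n_1+n_2+n_3$
equal to $0$ and $1$, respectively. The edge of type $i$ joins a white
vertex $n$ to $n+e_i$ and has weight $K_i(n)$. The Kasteleyn operator is
$(K\psi)(n)=\sum_iK_i(n)\psi(n+e_i)$. Our weights are stationary random
fields. They are always \emph{bounded}, meaning that they lie between two
positive constants. Periodic weights become an ergodic field after a
uniform random shift.

A matching of a finite set $\Lambda$ of white vertices is a choice of
disjoint edges, one at each vertex of $\Lambda$. For $B\in\R^3$, let
$Z_\Lambda(B)$ be the weighted number of matchings for the weights
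$e^{B_i}K_i$. It is submultiplicative in $\Lambda$. Let $\Lambda_L$ be the
rhombus $\{0\le n_1,n_3<L\}$. By the subadditive ergodic theorem \cite{AK},
$$
F_L(B)=L^{-2}\log Z_{\Lambda_L}(B)\longrightarrow F(B)
$$
almost surely and in $L^1$. Tiling by large rhombi gives
$\log Z_\Lambda\le|\Lambda|(F+o(1))$ in probability for dilates of any
polygon. In particular, the three orientations of the rhombus give the
same $F$. The surface tension is
$$
\sigma_K(s)=\sup_B\,\big(B\cdot s-F(B)\big),\qquad
s\in\Delta=\{s_i\ge0,\ s_1+s_2+s_3=1\}.
$$
It is nonrandom if $K$ is ergodic. It is bounded, convex and lower
semicontinuous on a polygon, hence continuous. Its gradients lie in
$\R^3/\R(1,1,1)$. Taking $B=\lambda e_i$, $\lambda\to\infty$, we find
\begin{equation}\label{corner}
\E\,\sigma_K(e_i)=-\E\log K_i\,.
\end{equation}
Multiplying $K_1,K_2,K_3$ by three constants adds an arbitrary affine
function to $\sigma_K$.

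\subsubsection{}

A perfect matching of the lattice has an integer height function on the
faces. Going counterclockwise around a white vertex, it changes by
$\mathbf 1_{\rm matched}-\delta_{i2}$ across the edge of type $i$. Let
$\lambda_s$ be a linear function that changes by $s_i-\delta_{i2}$. For
$s\in\Delta$, its integer part is a height function. Maxima and minima of
height functions are height functions.

\subsubsection{}

We write $\MA\sigma$ for the Monge--Amp\`ere measure of a convex function
on the interior $\Delta^\circ$, in the coordinates $s_1,s_2$, and put
$ds=ds_1ds_2$. We use the following standard facts \cite{Fi}.
The measure $\MA\sigma$ is weakly continuous and superadditive in $\sigma$
and satisfies the comparison principle. For a finite measure $\nu$, the
equation $\MA u=\nu$ has a solution $u_\nu$ vanishing on $\partial\Delta$,
and $u_\nu^2\le C\,\nu(\Delta^\circ)\dist(\cdot,\partial\Delta)$. The
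inequality $\MA\sigma\ge\pi^2ds$ is preserved by maxima. By a theorem of
Alexandrov, it implies strict convexity in $\Delta^\circ$.

\subsection{Harnack curves}

\subsubsection{Areas of holes}\label{sKO}

Let $R$ be the Ronkin function of the homogeneous equation, in
$z_1,z_2,z_3$, of a Harnack curve $\mathcal C$ of degree $d$. Isolated real
nodes are allowed. Let $\sigma_{\mathcal C}$ be the Legendre transform of
$d^{-2}R(dB)$. Then
\begin{equation}\label{MAH}
\MA\sigma_{\mathcal C}=\pi^2ds+\sum_p a_p\,\delta_p\,,\qquad
p\in\Delta^\circ\cap d^{-1}\Z^3,
\end{equation}
where $d^2a_p$ is the area of a hole of the amoeba. On each side of
$\Delta$ the function $\sigma_{\mathcal C}$ is convex, and linear between
points of $d^{-1}\Z^3$. Its slopes there are the logarithmic positions of
the \emph{boundary points}, where $\mathcal C$ meets the lines $z_i=0$.
By \cite[Theorems 4 and 6]{KO}, all such boundary values and all
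$a_p\ge0$ occur.

For weights of period $d$ the spectral curve is Harnack, and
$d^{-2}R(dB)$ is the free energy per white vertex of large tori \cite{KOS}.

\subsubsection{The slope map}\label{sslope}

The normalization $\Sigma$ of $\mathcal C$ has genus $g=\#\{a_p>0\}$.
Its real ovals $O_0,\dots,O_g$ cut it into two planar halves. The boundary
points lie on $O_0$, in three groups corresponding to $z_i=0$. We choose
the open half $\Sigma^+$ whose oriented boundary meets the groups in the
order $1,2,3$. Throughout, $\{i,j,k\}=\{1,2,3\}$ when these letters denote
types. Let $J_i\subset O_0$ be the arc between the groups $j$ and $k$.

There is a diffeomorphism $s$ from $\Sigma^+$ onto $\Delta^\circ$ minus the
atoms such that
\begin{equation}\label{slope}
\nabla\sigma_{\mathcal C}(s)=d^{-1}\big(\log|z_i|\big)_i\,,\qquad
s_i=\pm\frac{\arg(z_j/z_k)}{\pi d}+{\rm const}\,,
\end{equation}
see \cite{MR,KO2,BBS}. It is constant on each of $O_1,\dots,O_g$. On $O_0$
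it is constant between boundary points. Its values there are the vertices
of $\Delta$ and the break points of $\sigma_{\mathcal C}|_{\partial\Delta}$,
the value $e_i$ being taken exactly on $J_i$. By \eqref{slope} and the
Cauchy--Riemann equations, the Dirichlet energy density of $s_i$ is
\begin{equation}\label{energy}
ds_i\wedge*ds_i=\pi^{-1}\,\partial^2_{e_j-e_k}\sigma_{\mathcal C}\;ds\,.
\end{equation}

\subsubsection{Theta functions}\label{stheta}

For the following facts see \cite[Chapter VI]{Fay} or
\cite[Section 2]{BCT}. Take $O_1,\dots,O_g$ as $a$-cycles. The period matrix
is then $iY$ with $Y$ real. Write the Abel map based at $P_0\in O_0$ as
$A=\alpha+iy$. On the closure of $\Sigma^+$, the map $\alpha$ takes values in
$\T=\R^g/\Z^g$, while $y$ is single-valued, constant on each oval, and zero
on $O_0$. Put
$$
\Gamma_{jk}=\frac1\pi\int_{\Sigma^+}d\alpha_j\wedge dy_k=\frac{Y_{jk}}{2\pi},
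\qquad |x|^2=x\cdot\Gamma^{-1}x\quad(x\in\R^g).
$$
We denote the $L^2$ norm of a $1$-form $\beta$ by $\|\beta\|$. By the
Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\Big|\int_{\Sigma^+}d\alpha\wedge\beta\Big|^2\le\pi\|\beta\|^2,\qquad
\Big|\int_{\Sigma^+}dy\wedge\beta\Big|^2\le\pi\|\beta\|^2.
\end{equation}
Poisson summation gives, for the Riemann theta function,
\begin{equation}\label{poisson}
\theta(t)={\rm const}\sum_{m\in\Z^g}e^{-|t+m|^2/2},\qquad t\in\T\,.
\end{equation}
Set $w=\log\theta$. By \eqref{poisson}, the Hessian $w''$ satisfies
$w''+\Gamma^{-1}\ge0$. Since $w''$ has mean zero, it follows that
\begin{equation}\label{semi}
\|\partial_x\partial_vw\|_1\le2\,|x|\,|v|\,.
\end{equation}
Norms $\|\cdot\|_p$ and means $\langle\cdot\rangle$ on $\T$ refer to Haar
measure.

For real $t$, the function $\theta(t+A(P))$ has one zero on each of
$O_1,\dots,O_g$ and no others. Fay's trisecant identity says that there is a
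meromorphic function $f_t$ on $\Sigma$ with
\begin{equation}\label{fay}
f_t(P)-f_t(Q)=\kappa(P,Q)\,
\frac{\theta(t)\,\theta(t+A(P)+A(Q))}{\theta(t+A(P))\,\theta(t+A(Q))}\,.
\end{equation}
Here $\kappa(P,Q)$ is a constant multiple of $E(P,Q)/(E(P,P_0)E(Q,P_0))$,
and $E$ is the prime form. The function $f_t$ can be taken real. It has
degree $g+1$ and one pole on each oval, and its principal part at $P_0$ does
not depend on $t$. Hence it maps each oval bijectively onto
$\R\cup\infty$. With the right sign of $\kappa$, it maps $\Sigma^+$ to the
upper half-plane.

\subsection{Lorentzian matrices}\label{sLor}

Call a symmetric matrix with positive entries \emph{Lorentzian} if it has
exactly one positive eigenvalue. Such a matrix is the Gram matrix of
timelike vectors in a Minkowski space. So its entries are
$d_ud_v\cosh\varrho_{uv}$, where $d_u>0$ and the $\varrho_{uv}$ are the
distances between points of a hyperbolic space.

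We need three properties of the class of \emph{denormalized Lorentzian}
homogeneous polynomials $\sum c(n)x^n$, see \cite{BH} and
\cite[Lemmas 4.7 and 4.8]{BLP}. A polynomial is in the class if all the
matrices $\big(c(n+e_u+e_v)\big)_{uv}$ are Lorentzian. For any polynomial in
the class, these matrices have at most one positive eigenvalue. Finally,
the class is closed under setting two variables equal and under taking the
coefficient of a power of one variable.

\section{The spectral problem for ergodic weights}

\subsection{Statement of the inverse theorem}

Our main result is the following.

\begin{Theorem}\label{t1}
Let $\sigma$ be a continuous convex function on $\Delta$ which is piecewise
linear on $\partial\Delta$. Suppose that $\MA\sigma=\pi^2ds+\nu$, where
$\nu\ge0$ has compact support in $\Delta^\circ$. Then $\sigma=\sigma_K$ for
a bounded stationary ergodic field of weights $K$.
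\end{Theorem}

It is proved in Section~\ref{sproof}. Together with Proposition~\ref{MAin}
below, it describes all surface tensions away from $\partial\Delta$.

\begin{Theorem}\label{t2}
For a continuous function $\sigma$ on $\Delta$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\sigma$ is convex and $\MA\sigma\ge\pi^2ds$;
\item[(ii)] for each compact set $X\subset\Delta^\circ$ there are bounded
ergodic weights $K$ with $\sigma_K=\sigma$ on $X$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Proposition~\ref{MAin} shows that (ii) implies (i). Assume (i). Let $\rho$
solve $\MA\rho=\pi^2ds+a\delta_c$, where $c$ is the center of $\Delta$, with
constant boundary value $1+\max\sigma$. Comparison with a cone shows that
$\rho<\sigma$ on $X$ for large $a$. Near $\partial\Delta$ we have
$\rho>\sigma$. So Theorem~\ref{t1} applies to $\max(\sigma,\rho)$.
\end{proof}

In the rest of this section, $K$ is bounded and ergodic.

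\subsection{The Monge--Amp\`ere inequality}

For a height function $h_0$, let $Z_L(B;h_0)$ be the part of
$Z_{\Lambda_L}(B)$ that comes from perfect matchings agreeing with the
matching of $h_0$ at all white vertices outside $\Lambda_L$.

\begin{Lemma}\label{flat}
Given $B$ and $\delta>0$, there is $\varepsilon>0$ such that the following
holds with probability tending to $1$ as $L\to\infty$. There is a slope
$s\in\Delta$, depending on $K$ and $L$, such that
$\log Z_L(B;h_0)\ge L^2(F(B)-\delta)$ whenever
$|h_0-\lambda_s|\le\varepsilon L$ on $\Lambda_L$.
\end{Lemma}

\begin{proof}
Take the joint law of $K$ and the Boltzmann matching of $\Lambda_N$, average
it over translations, and let $N\to\infty$ along a subsequence. The limit is
a stationary law of a pair $(K,M)$. By stationarity, $M$ is a perfect
matching. Conditional entropy is subadditive, and it is concave and upper
semicontinuous in the law. Therefore
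$$
L^2F(B)\le {\rm Ent}\big(M|_{\Lambda_L}\,\big|\,K|_{\Lambda_L}\big)
+\E\log{\rm weight}(M|_{\Lambda_L})\,.
$$
Call a height function flat if it is within $\delta^3L$ of some $\lambda_s$
on $\Lambda_L$. By the ergodic theorem, that of $M$ is flat with probability
$1-o(1)$. So the right side is at most $\E\log Z^{\rm flat}+o(L^2)$, where
$Z^{\rm flat}$ counts flat matchings only. As
$Z^{\rm flat}\le Z_{\Lambda_L}$, we get $L^{-2}\log Z^{\rm flat}\to F(B)$ in
probability. Using a finite net of slopes, we may keep only those height
functions $h$ that are within $O(\delta^3L)$ of a single $\lambda_r$.

If all $r_i\ge1/6$, put $h'=h$ and $s=r$. Otherwise, with $c$ the center of
$\Delta$, put $s=(1-\delta)r+\delta c$ and
$$
h'=\max_{k\in\Z}\,\min\Big(h+k\lfloor\delta^3L\rfloor,\
\lfloor\lambda_c\rfloor-k\lfloor(1-\delta)\delta^2L\rfloor\Big).
$$
This inserts thin strips of slope $c$, of total area $O(\delta L^2)$. In
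both cases $h'=\lambda_s+O(\delta^2L)$ and all $s_i\ge\delta/3$.

Let $\varepsilon=\delta^3$. Truncate $h'$ between the smallest and the
largest height function counted by $Z_L(B;h_0)$. This changes it only within
distance $O(\delta L)$ of the boundary. Altogether $O(\delta L^2)$ edges were
changed. The change of weight and the multiplicity of this map are therefore
at most $\exp O(L^2\delta\log(1/\delta))$. It remains to rename $\delta$.
\end{proof}

In Lemma~\ref{flat} we may take $h_0=\lfloor\lambda_{s'}\rfloor$ with
$s'\in\Delta\cap L^{-1}\Z^3$ close to $s$. The matchings counted are then
matchings of the $L\times L$ torus. Conversely, each matching of the torus is
counted by $Z_{\Lambda_L}$. So, for periodic weights, $F$ and $\sigma_K$ are
those of \cite{KOS}.

\begin{Proposition}\label{MAin}
We have $\MA\sigma_K\ge\pi^2ds$. In particular, $\sigma_K$ is strictly convex
in $\Delta^\circ$.
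\end{Proposition}

\begin{proof}
Extend the weights on $\Lambda_L$ periodically. The free energy of the
extension lies between $L^{-2}\log Z_L(B;h_0)$, for $h_0$ as above, and
$F_L(B)$. So it tends to $F(B)$ in probability. Along a subsequence, the
surface tensions converge almost surely to $\sigma_K$ in $\Delta^\circ$.
Each of them satisfies \eqref{MAH}.
\end{proof}

\subsection{Waves}

A \emph{wave} is a solution of $K\psi=0$ of the form
$\psi(n)=(-1)^{n_2}e^{\ell(n)+i\pi H(n)}$, with $\ell$ and $H$ real, such
that at each white vertex $n$ the numbers
$$
h_3=H(n+e_2)-H(n+e_1),\quad h_1=H(n+e_3)-H(n+e_2),\quad h_2=1-h_1-h_3
$$
are nonnegative. Waves take the place of points of the spectral curve.

\begin{Proposition}\label{osc}
Suppose that $K$ and the increments of $\ell$ and $H$ are jointly stationary,
ergodic and integrable. Let $B$ be the mean gradient of $\ell$, and let
$S=\E(h_1,h_2,h_3)$. Then $B\in\partial\sigma_K(S)$.
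\end{Proposition}

\begin{proof}
Replacing $K_i$ by $e^{B_i}K_i$, we may assume that $B=0$. We first show that
\begin{equation}\label{dird}
F(\lambda e_3)-F(0)\ge\lambda S_3\,,\qquad\lambda>0\,.
\end{equation}
The estimates below hold with probability tending to $1$. By the ergodic
theorem for cocycles, after subtracting constants we have $\ell=o(L)$ along
the boundary of $\Lambda_L$, and $H$ is linear there up to $o(L)$.

By the \emph{bottom row} we mean the black neighbors of $\Lambda_L$ with
$n_3=0$, other than the two end ones. Along it $H$ is monotone, with steps
$h_3\le1$. Choose $\vartheta$ with $|\cos(\vartheta+\pi H)|\ge L^{-2}$ on this
row, and put $u=\Re(e^{i\vartheta}\psi)$. The row contains a sequence of
vertices $b_1,b_2,\dots$ at which $(-1)^{n_2}u$ alternates in sign, and whose
counting function is linear with density $S_3$, up to $o(L)$.

For a set $I$ of boundary black vertices, let $Z(I)$ be the weighted number
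of matchings of $\Lambda_L$ that cover all its neighbors except those in $I$.
It is the absolute value of a maximal minor of $K$. If $J$ has one more
element than such sets, then $Ku=0$ gives, by Cramer's rule,
\begin{equation}\label{cramer}
\sum_{b\in J}\pm\,u(b)\,Z(J\setminus b)=0\,.
\end{equation}
For consecutive elements of $J$ in the bottom row, at distance $m$, the signs
differ by $(-1)^{m+1}$. This is Kasteleyn's rule for the face of length
$2m+2$ obtained by joining both to a new white vertex, see \cite{Sp}.

We claim that there is a set $I$, with at least $(S_3-\delta)L$ vertices in
the bottom row, such that $\log Z(I)\ge L^2(F(0)-2\delta)$. Let $s$ be the
slope from Lemma~\ref{flat}. If $s_3\ge S_3$, the set $I$ given by
$h_0=\lfloor\lambda_s\rfloor$ will do. If $s_3<S_3$, thin out the sequence
$b_r$ evenly to density $s_3$. Extend the resulting height function along the
bottom to $h_0=\lambda_s+o(L)$, by truncating $\lfloor\lambda_s\rfloor$
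between its two extreme extensions. This gives a set $I$ with
$\log Z(I)\ge L^2(F(0)-\delta)$ that meets the bottom row only in vertices
$b_r$.

Let $b_r$ be the first of them missing from $I$, and apply \eqref{cramer} to
$J=I\cup b_r$. The terms $b_1,\dots,b_r$ all have the same sign. Hence some
other $b\in J$ satisfies $Z(J\setminus b)\ge e^{-o(L)}Z(I)$. Replace $I$ by
$J\setminus b$ and repeat. After at most $L$ steps, $I$ contains all $b_r$.
This proves the claim.

Counting vertices row by row shows that any matching in $Z(I)$ has at least
$(S_3-\delta)L-r$ edges of type $3$ in its $r$th row. Split $\Lambda_L$ into
the first $\eta L$ rows and the rest, and apply the field $\lambda e_3$ in the
first part. We obtain
$$
F(0)-2\delta\le\eta\big(F(\lambda e_3)-\lambda(S_3-\delta-\eta)\big)
+(1-\eta)F(0)\,.
$$
Letting $\delta\to0$ and then $\eta\to0$ gives \eqref{dird}.

The same argument applies to $e_1$ and $e_2$. So for each $i$ the set
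$\partial F(0)$ of minimizers of $\sigma_K$ contains a point with
$s_i\ge S_i$. By Proposition~\ref{MAin}, this set is a point, or a segment in
a side of $\Delta$. In both cases it must contain $S$.
\end{proof}

\section{Theta functions of large genus}

In this section $\Sigma$ is any $M$-curve, with the notation of
Section~\ref{stheta}, and $C$ denotes absolute constants.

\subsection{A Hilbert space on the disc}

\begin{Lemma}\label{disc}
Let $\varrho$ be the hyperbolic distance on the unit disc. There is a Hilbert
space $\cH$ of smooth functions modulo constants whose dual norm, on compactly
supported measures of total mass zero, is
\begin{equation}\label{norm}
\|\mu\|^2=-\tfrac12\iint\log\cosh\varrho\;d\mu\,d\mu\,.
\end{equation}
It is positive on nonzero measures of finite support. We have
$\|du\|^2\le\pi\|u\|_\cH^2$. Harmonic functions of finite energy lie in $\cH$
and give equality. The kernel $\sqrt{\cosh\varrho}$ is Lorentzian on any finite
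set.
\end{Lemma}

\begin{proof}
In Klein coordinates,
$\cosh\varrho=(1-p\cdot p')/\sqrt{(1-|p|^2)(1-|p'|^2)}$. The power series of
$-\log(1-x)$, $1-\sqrt{1-x}$ and $1/(1-x)$ have positive coefficients. They
show, in turn, that \eqref{norm} is positive, that $\sqrt{\cosh\varrho}$ is
Lorentzian, and that $1/\cosh\varrho$ is a positive definite kernel.

Up to functions of one variable, the Neumann Green function of the disc is
$-\frac1{2\pi}\log\sinh\varrho$. The kernel
$\log\cosh\varrho-\log\sinh\varrho=-\frac12\log(1-\cosh^{-2}\varrho)$ is
positive definite. So for $\mu=d\gamma$, with $\gamma$ a compactly supported
$1$-form, \eqref{norm} is at most $\pi\|\gamma\|^2$. By duality,
$\|du\|^2\le\pi\|u\|^2_\cH$.

A harmonic polynomial is, up to a constant,
$u(\zeta)=-\int\log|\zeta-\zeta'|\,d\mu(\zeta')$, where $\mu$ is a smooth
measure of mass zero on the unit circle, and $\int u\,d\mu=\|du\|^2/\pi$. Move
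$\mu$ to the circle of radius $r$ and let $r\to1$. Since
$$
\cosh\varrho=\frac{|1-\zeta\bar\zeta'|^2+|\zeta-\zeta'|^2}
{(1-|\zeta|^2)(1-|\zeta'|^2)}\,,
$$
the corresponding elements of $\cH$ tend to $u$, and their squared norms tend
to $\int u\,d\mu$. This gives the reverse inequality for harmonic polynomials,
and then for all harmonic functions of finite energy.
\end{proof}

\subsection{Two inequalities}

For a function $G$ on $\T$, define
$$
\Lip G=\sup\big\{|G(t+\alpha(Q))-G(t)|\ :\ t\in\T,\ Q\in\Sigma^+\big\}.
$$

\begin{Theorem}\label{t3}
(a) For any $t\in\T$ and any smooth real $1$-form $\gamma$ on the closure of
$\Sigma^+$,
$$
\iint\sum_{j,k}\partial_j\partial_kw\big(t+\alpha(P)+\alpha(Q)\big)\,
(d\alpha_j\wedge\gamma)(P)\,(d\alpha_k\wedge\gamma)(Q)\le\pi\|\gamma\|^2.
$$
(b) Let $V$ be a disc with closure in $\Sigma^+$, and let $\xi$ be a tangent
vector to $V$ of hyperbolic length $1$. Then $x=d\alpha(\xi)$ satisfies
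$\Lip\partial_xw\le4$.
\end{Theorem}

\begin{proof}
Cut $\Sigma^+$ along disjoint smooth arcs from $O_0$ to $O_1,\dots,O_g$,
avoiding $V$. Lift the resulting disc $U$ to the universal cover. Each
interior point $p$ of the $j$th arc has two lifts $p^\pm\in\partial U$, and
$\alpha_k(p^+)-\alpha_k(p^-)=\delta_{jk}$. Enlarge $U$ to discs $U_\varepsilon$
by adding thin neighborhoods of the lifted open arcs, which shrink as
$\varepsilon\to0$. Let $\cH$ be the space of Lemma~\ref{disc} for
$U_\varepsilon$, and put $\mu_p=\delta_{p^+}-\delta_{p^-}\in\cH^*$.

Let $\cE\subset\cH$ consist of the functions $u$ whose jump $\mu_p(u)$ is
constant along each arc, and let $\cE_0\subset\cE$ be the subspace where all
jumps vanish. Let $\alpha_j^\varepsilon$ be the projection of $\alpha_j\in\cE$
to the orthogonal complement of $\cE_0$, and let $\Gamma^\varepsilon$ be the
Gram matrix of these projections. A linear combination of the $\alpha_j$ is
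harmonic with Neumann boundary conditions, so it minimizes the energy on $U$
for its jumps. By Lemma~\ref{disc},
$$
\Gamma\le\Gamma^\varepsilon\le
\frac1\pi\Big(\int_{U_\varepsilon}d\alpha_j\wedge dy_k\Big)_{jk}
\longrightarrow\Gamma\,.
$$
Hence $\Gamma^\varepsilon\to\Gamma$ and
$\|\alpha_j^\varepsilon-\alpha_j\|_\cH\to0$. Fix $P_*\in U$ and normalize
$\alpha^\varepsilon(P_*)=\alpha(P_*)$. Then $\alpha^\varepsilon\to\alpha$
pointwise in $U$. Define $\theta_\varepsilon$ by \eqref{poisson} with
$\Gamma^\varepsilon$ in place of $\Gamma$. Then
$w_\varepsilon=\log\theta_\varepsilon\to w$ uniformly.

Let $N(P,Q)$ be the inner product of $\delta_P-\delta_{P_*}$ and
$\delta_Q-\delta_{P_*}$ in $\cE_0^*$. We prove below the following.

\begin{Lemma}\label{lor}
For every $t$, the kernel
$\mathcal Z(P,Q)=e^{-N(P,Q)}\,
\theta_\varepsilon\big(t+\alpha^\varepsilon(P)+\alpha^\varepsilon(Q)\big)$
is Lorentzian on any finite subset of $U$.
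\end{Lemma}

Thus $\mathcal Z(P,Q)=d_Pd_Q\cosh r(P,Q)$, where $r$ is a distance in a
hyperbolic space. The positivity of \eqref{norm} holds in any dimension, so
$\iint\log\mathcal Z\,d\mu\,d\mu\le0$ for measures of mass zero. Take
$\mu=d\gamma$, with $\gamma$ compactly supported in $\Sigma^+$. A function
$u\in\cE_0$ descends from $U$ to a continuous function on $\Sigma^+$, so
$|\int u\,d\gamma|\le\sqrt\pi\,\|u\|_\cH\|\gamma\|$. This means that
$\iint N\,d\gamma\,d\gamma\le\pi\|\gamma\|^2$. As $\varepsilon\to0$ we get
$$
\iint w\big(t+\alpha(P)+\alpha(Q)\big)\,d\gamma(P)\,d\gamma(Q)
\le\pi\|\gamma\|^2.
$$
Integration by parts gives (a) for these $\gamma$, and they are dense in $L^2$.

For (b), let $P,P'\in V$ be at distance $\varrho$ in $V$. Their distance in
$U_\varepsilon$ is at most $\varrho$. From
$w_\varepsilon''\ge-(\Gamma^\varepsilon)^{-1}$ and the orthogonal decomposition
of $\cE$ we find
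$$
2\log\cosh r(P,P')=\log\frac{\mathcal Z(P,P')^2}
{\mathcal Z(P,P)\,\mathcal Z(P',P')}
\le\|\delta_P-\delta_{P'}\|^2_{\cE^*}\le\log\cosh\varrho\,.
$$
So $r(P,P')\le\varrho$, and the triangle inequality gives
$$
\Big|\log\frac{\mathcal Z(P,Q)\,\mathcal Z(P',Q')}
{\mathcal Z(P',Q)\,\mathcal Z(P,Q')}\Big|\le2\varrho\,.
$$
The logarithm is the sum of a constant and a second difference of
$w_\varepsilon$, and the latter has mean zero in $t$. Hence the second
difference is at most $4\varrho$ in absolute value. Now let $\varepsilon\to0$,
then $P'\to P$ and $Q'\to P_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lor}]
Let $P_1,\dots,P_r$ be the given points, which we may take distinct from $P_*$.
Choose a point $p_j$ on each arc, and a finite set $X$ of points of the arcs
containing all $p_j$. Put $\tau=\sum t_j\mu_{p_j}$. For integer vectors $n$ of
sum zero, indexed by $P_1,\dots,P_r,P_*$ and the points $p^\pm$, $p\in X$, set
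$$
c(n)=\exp\Big(-\tfrac12\big\|\tau+{\textstyle\sum_u}\,n_u\delta_u\big\|^2\Big).
$$
If $n$ has sum $-2$, then by \eqref{norm} the matrix $c(n+e_u+e_v)$ has the form
$d_ud_v\sqrt{\cosh\varrho(u,v)}$, so it is Lorentzian. Thus
$\sum_{n\ge-R}c(n)\prod x_u^{n_u+R}$ is denormalized Lorentzian. For each
$p\in X$, set $x_{p^+}=x_{p^-}$ and take the coefficient of the $2R$th power.
Letting $R\to\infty$, we see that the matrix
\begin{equation}\label{glued}
\sum_{m\in\Z^g}\ \sum_{\lambda\in\mathcal L}e^{-\|z^{ab}_m+\lambda\|^2/2},\qquad
z^{ab}_m=\delta_{P_a}+\delta_{P_b}-2\delta_{P_*}+\sum_j(t_j+m_j)\mu_{p_j}\,,
\end{equation}
indexed by $a$ and $b$, is Lorentzian. Here $\mathcal L$ is the lattice generated
by the differences $\mu_p-\mu_{p'}$ with $p,p'\in X$ on the same arc.

Let $X$ increase to a dense set. The closure of the union of the lattices is a
closed group containing the smooth curves $\mu_p-\mu_{p_j}$. So it contains their
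tangent lines, and it equals their closed linear span $W$, which is the
annihilator of $\cE$. For any $z$,
\begin{equation}\label{ban}
e^{-\dist(z,\mathcal L)^2/2}\le
\frac{\sum_{\lambda}e^{-\|z+\lambda\|^2/2}}{\sum_{\lambda}e^{-\|\lambda\|^2/2}}
\le e^{-\dist(z,W)^2/2}.
\end{equation}
For the first inequality, reduce $z$ modulo $\mathcal L$ and pair $\lambda$ with
$-\lambda$. The second holds because a periodized Gaussian has positive Fourier
coefficients. By dominated convergence, \eqref{glued} tends after normalization
to $\sum_m\exp(-\frac12\|z^{ab}_m\|^2_{\cE^*})$. Decompose $\cE$ into $\cE_0$ and
the span of the $\alpha_j^\varepsilon$. The limit is then $\mathcal Z(P_a,P_b)$,
up to factors $d_ad_b$ and a fixed shift of $t$.
\end{proof}

\subsection{A commutator estimate}

Let $\beta$ be a smooth real $1$-form on the closure of $\Sigma^+$ whose
restriction to each oval is zero. Define
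$$
D_\beta G(t)=\int_{\Sigma^+}G(t+\alpha)\,d\beta
=-\int_{\Sigma^+}\nabla G(t+\alpha)\cdot d\alpha\wedge\beta\,.
$$
By Theorem~\ref{t3}(a), $D_\beta^2w\le\pi\|\beta\|^2$. Its mean is zero, so
\begin{equation}\label{DD}
\|D_\beta^2w\|_1\le2\pi\|\beta\|^2.
\end{equation}

\begin{Proposition}\label{comm}
For $x,v\in\R^g$ and smooth real $G$, we have
$\|D_\beta\partial_xw\|_2\le C\|\beta\|\,|x|$ and
$$
|\langle G\,\partial_v\partial_xw\rangle|\le C\,|v|\,|x|\Lip G\,,\qquad
|\langle G\,D_\beta\partial_xw\rangle|\le C\,\|\beta\|\,|x|\Lip G\,.
$$
\end{Proposition}

\begin{proof}
On vector fields $X$ on $\T$, use the Hilbert norm
$\|X\|_*^2=\langle\bar X\cdot(w''+2\Gamma^{-1})X\rangle$. Since
$w''+\Gamma^{-1}\ge0$, we have $|\langle x\cdot w''X\rangle|\le C|x|\,\|X\|_*$.
For a function $u$ on $\T$, put
$$
X_u(t)=\int_{\Sigma^+}u(t-\alpha)\,d\alpha\wedge\beta\,.
$$
Let $u$ be real. In the triple integral $\langle X_u\cdot w''X_u\rangle$,
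substitute $t=t'+\alpha(P)+\alpha(Q)$. It becomes the mean over $t'$ of the left
side of Theorem~\ref{t3}(a) for the form $\gamma=u(t'+\alpha)\beta$. Together with
\eqref{CS}, this gives
\begin{equation}\label{bdd}
\|X_u\|_*^2\le3\pi\,\|\beta\|^2\|u\|_2^2\,,
\end{equation}
and the same follows for complex $u$. Also,
\begin{equation}\label{adj}
\langle u\,D_\beta\partial_xw\rangle=-\langle x\cdot w''X_u\rangle\,,
\end{equation}
which proves the first claim.

The vector field $e^{-izG}X_{e^{izG}}$ is an entire function of $z$ of exponential
type at most $\Lip G$. By \eqref{bdd} its norm is at most $C\|\beta\|$ for real
$z$. Bernstein's inequality bounds its derivative at $z=0$:
\begin{equation}\label{bern}
\|X_G-G\,X_1\|_*\le C\,\|\beta\|\Lip G\,.
\end{equation}

Take $\beta=\pi^{-1}d(y\cdot\Gamma^{-1}v)$. Then $X_1=v$ and
$\pi\|\beta\|^2=|v|^2$. This form is closed and vanishes along the boundary, so
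$X_G$ is divergence-free by Stokes' formula. Hence
$\langle x\cdot w''X_G\rangle=0$, and \eqref{bern} gives the second claim. For
general $\beta$, use \eqref{adj} and \eqref{bern} to replace $X_G$ by $GX_1$. Then
apply the second claim to the constant vector $v=X_1$, which is bounded by
\eqref{CS}.
\end{proof}

\subsection{Self-averaging}

\begin{Proposition}\label{self}
Let $D=\partial_v$ with $|v|\le R$, or $D=D_\beta$ with $\|\beta\|\le R$ and
$\int|d\beta|=2$. For any $\varepsilon,\lambda>0$ there is a decomposition
$Dw=G_1+G_2$ such that
$$
\|G_1\|_1\le M\,,\qquad\|\partial_{x+x'}G_2\|_1\le\varepsilon+CR\,|x'|
$$
for all $x'$ and all $x$ with $|x|\le\lambda$ and $\Lip\partial_xw\le\lambda$.
The number $M$ depends only on $\varepsilon$, $\lambda$ and $R$.
\end{Proposition}

\begin{proof}
Write $\varphi=\partial_xw$, and let $C'$ denote constants that depend only on
$\lambda$ and $R$.

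If $D=\partial_v$, put $G_2=N^{-1}\int_0^NDw(t+\tau v)\,d\tau$. By \eqref{semi},
$\|G_1\|_1\le NR^2$ and $\|\partial_{x'}G_2\|_1\le2R|x'|$. The function
$G=\varphi(t+Nv)-\varphi(t)=N\partial_xG_2$ has $\Lip G\le2\lambda$. By
Proposition~\ref{comm},
$$
\|G\|_2^2=\int_0^N\langle G\;\partial_v\varphi(t+\tau v)\rangle\,d\tau\le C'N\,.
$$
It remains to take $N$ large.

If $D=D_\beta$, write $D=A_+-A_-$, where $A_\pm$ are averages of translations by
points $\alpha(P)$. The operator $\mathcal G=A_++A_-^*-2$ generates a semigroup of
averaging operators. Let $i\xi_m-q_m$ and $D_m$ be the Fourier multipliers of
$\mathcal G$ and $D$, and let $\varphi_m$ be the Fourier coefficients of $\varphi$.
Then $\Im D_m=\xi_m$ and $|\Re D_m|\le q_m$. From $\Lip\varphi\le\lambda$ we get
$\sum q_m|\varphi_m|^2\le\lambda^2$. Proposition~\ref{comm} with
$G=e^{\tau\mathcal G}\varphi$ now gives
$$
\sum_m|\varphi_m|^2e^{-\tau q_m}\,\xi_m\sin\tau\xi_m\le C'\,,\qquad\tau\ge0\,.
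$$
Integrating against $\delta e^{-\delta\tau}d\tau$, we obtain
$$
\sum_m|\varphi_m|^2\,\frac{\delta\,\xi_m^2}{(\delta+q_m)^2+\xi_m^2}\le C'\,.
$$
Suppose that $|D_m|\le\delta$. Then $(\Re D_m)^2\le\delta q_m$. If $q_m>\delta$,
then also $\xi_m^2\le\delta q_m$, and otherwise the denominator is at most
$5\delta^2$. Therefore
$\sum_{|D_m|\le\delta}|D_m\varphi_m|^2\le C'\delta$.

Put $G_2=(1-D^*D/4)^NDw$. By the first claim of Proposition~\ref{comm},
$$
\|\partial_{x'}G_2\|_2\le CR\,|x'|\,,\qquad
\|\partial_xG_2\|_2^2\le C'\delta+C'(1-\delta^2/4)^{2N}.
$$
Take $\delta$ small and then $N$ large. The function $G_1$ is obtained by applying
a polynomial in $D$ and $D^*$ to $D^2w$, so \eqref{DD} bounds it in $L^1$.
\end{proof}

\section{Construction of the weights}\label{sproof}

Let $\sigma$ be as in Theorem~\ref{t1}. From now on, constants may depend on
$\sigma$ and on a compact set of slopes, but not on the degree $d$.

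\subsection{Approximating curves}

Choose nonzero measures $\nu_d\to\nu$ on $\Delta^\circ\cap d^{-1}\Z^3$, supported
in the interior of a fixed closed triangle $\Delta'\subset\Delta^\circ$. Round the
boundary break points of $\sigma$ to $d^{-1}\Z^3$, and interpolate $\sigma$
linearly between these points and the vertices. Section~\ref{sKO} gives Harnack
curves $\mathcal C_d$ with these data. Write $\sigma_d=\sigma_{\mathcal C_d}$. By
the comparison principle,
$$
u_{\nu_d}-o(1)\le\sigma_d-\sigma\le-u_\nu+o(1)\,.
$$
So any limit of $\sigma_d$ has the boundary values and the Monge--Amp\`ere measure
of $\sigma$. Hence $\sigma_d\to\sigma$ uniformly.

The second derivatives of bounded convex functions have bounded integrals over
compact sets. By \eqref{energy}, the pull-back under $s$ of a fixed smooth $1$-form
with compact support in $\Delta^\circ$ has bounded $L^2$ norm on $\Sigma^+$.

The set $s^{-1}(\Delta^\circ\setminus\Delta')$ is an annulus. Let $\zeta$ map it
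conformally onto a round annulus whose outer circle $|\zeta|=1$ corresponds to
$O_0$. We take $P_0$ to be the midpoint of $J_2$ and put $\zeta(P_0)=1$.

\begin{Lemma}\label{collar}
For each compact $X\subset\Delta^\circ$ there is $r<1$, independent of $d$, such
that the annulus contains $\{r<|\zeta|<1\}$ and this region is disjoint from
$s^{-1}(X)$. The lengths of the arcs $\zeta(J_i)$ are bounded below.
\end{Lemma}

\begin{proof}
We may assume that $X$ is a triangle containing $\Delta'$. A fixed cutoff function
of $s$ has bounded energy, so the modulus of $s^{-1}(\Delta^\circ\setminus X)$ is
bounded below. The first claim follows from Gr\"otzsch's theorem.

For some $c>0$, the harmonic function $s_i\le1$ is at most $1-c$ on all of the
boundary of the annulus except $J_i$. Fix an interior slope with $s_i>1-c/2$. Seen
from the corresponding point, $J_i$ has harmonic measure at least $1/2$. By the
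first claim this point stays away from the unit circle, which proves the second.
\end{proof}

We regard $\alpha$ and $y$ as functions of the slope $s$. Let
$\chi\in C_c^\infty(\Delta^\circ)$ satisfy $\int\chi\,ds=0$, and let $G$ be one of
the two functions
\begin{equation}\label{twoG}
\int\chi(s)\,w\big(t+\alpha(s)\big)\,ds\,,\qquad
\int\chi(s)\,y(s)\cdot\nabla w(t)\,ds\,.
\end{equation}

\begin{Proposition}\label{slow}
For each $\varepsilon>0$ there is $M$, independent of $d$, such that for all $L$,
all $T_1,\dots,T_L\in O_0$ and all signs,
$$
\big\|G\big(t\pm\alpha(T_1)\pm\dots\pm\alpha(T_L)\big)-G(t)\big\|_1
\le M+\varepsilon L\,.
$$
\end{Proposition}

\begin{proof}
Normalize $\int|\chi|\,ds=2$. The form $\chi\,ds$ has a compactly supported
primitive. Its pull-back $\beta$ has bounded norm and vanishes along the ovals. Up
to sign, the functions \eqref{twoG} are $D_\beta w$ and $\partial_vw$ with
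$v=\int dy\wedge\beta$, and $|v|$ is bounded by \eqref{CS}.

The holomorphic forms $m\cdot dA$, $m\in\R^g$, extend to $r<|\zeta|<1/r$, where
their squared $L^2$ norms are at most $C\,m\cdot\Gamma m$. By the mean value
inequality, $\alpha$ is uniformly Lipschitz in $\zeta$ near the unit circle, for
the norm $|\cdot|$. So we can write $\alpha(T)=x+x'$, where $x$ is the integral of
$d\alpha$ along an arc of $|\zeta|=1-\varepsilon$, and $|x|\le C$,
$|x'|\le C\varepsilon$. By Theorem~\ref{t3}(b),
$\Lip\partial_xw\le C/\varepsilon$. Apply Proposition~\ref{self}. The term $G_1$
contributes a bounded amount, and $G_2$ contributes $O(\varepsilon)$ for each of
the $L$ steps.
\end{proof}

\subsection{Random periodic weights}

Arrange the $d$ boundary points on $z_i=0$, counted with multiplicity, in a
$d$-periodic sequence $T^i_m$. The number of distinct points is bounded. So we can
do this in such a way that each point occurs in each interval with its proper
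frequency, up to a bounded error. Shift the three sequences independently and
uniformly. Let $t_0\in\T$ be uniform and independent of the shifts. For $n\in\Z^3$,
define
$$
t_{n+e_i}=t_n+\alpha(T^i_{n_i})\,,\qquad x_i(n)=f_{t_n}(T^i_{n_i})\,,\qquad
K_i(n)=|x_j(n)-x_k(n)|\,.
$$
Note that $x_1<x_2<x_3$. The weights are stationary, and they have period $d$ by
Abel's theorem. By \eqref{fay} they are gauge equivalent to Fock's weights
\cite{Fo}.

For $P\in\Sigma^+$, put $g_P(t)=\log\theta(t+A(P))-w(t)$. This is single-valued on
$\T$, as one sees by moving $P$ to $P_0$. By \eqref{fay},
\begin{equation}\label{incr}
\log\big(f_{t_n}(P)-x_i(n)\big)=
\log\kappa(P,T^i_{n_i})+g_P(t_{n+e_i})-g_P(t_n)\,.
\end{equation}
Hence the left side is the increment from $n$ to $n+e_i$ of a function
$\ell+i\pi H$. The identity $K_1(z-x_1)-K_2(z-x_2)+K_3(z-x_3)=0$ shows that it
defines a wave $\psi_P$. The numbers $h_i$ are the harmonic measures, seen from
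$f_{t_n}(P)$, of the three arcs between $x_1,x_2,x_3$.

The product of $\kappa(P,T^j_m)/\kappa(P,T^k_m)$ over a period is a constant
multiple of $z_j/z_k$, because their logarithmic differentials have the same poles,
residues and $a$-periods. So $\psi_P$ is a Bloch function, and the spectral curve
of $K$ is a rescaling of $\mathcal C_d$. In particular,
$\bar\sigma_d=\E\,\sigma_K$ differs from $\sigma_d$ by an affine function.
Averaging \eqref{incr} and comparing with \eqref{slope}, we get
\begin{equation}\label{means}
\E\,(h_1,h_2,h_3)=s(P)\,,\qquad
\E\,\nabla\ell=b_d(s(P))\,,\quad b_d=\nabla\sigma_d+c_d\,,
\end{equation}
with a constant vector $c_d$. The sign and the constant in the first formula are
fixed by the values on the arcs $J_i$.

\begin{Lemma}\label{bounds}
The weights are bounded uniformly in $d$. If $s(P)$ lies in a compact subset of
$\Delta^\circ$ and $T,T'$ are boundary points, then each moment in $t$ of
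$$
\log\frac{f_t(P)-f_t(T)}{f_t(P)-f_t(T')}
$$
is bounded uniformly in $d$ and $P$.
\end{Lemma}

\begin{proof}
Normalize $\kappa$ so that $f_t$ has the same principal part at $P_0$ as
$f^0=i(1+\zeta)/(1-\zeta)$. Then $f_t-f^0$ is holomorphic in $r<|\zeta|<1/r$ and
real on the unit circle. So the positive harmonic function $\Im f_t$ has mean $1$ on
$|\zeta|=\sqrt r$. By Harnack's inequality, it lies there between two positive
constants. By the maximum principle, the derivative of $f_t-f^0$ along the unit
circle is bounded, and that of $f_t$ is bounded below. Hence the derivatives of
$f_t$ and $f^0$ along the circle have bounded ratios. With Lemma~\ref{collar}, this
bounds the weights.

The imaginary part of the logarithm is bounded by $\pi$. Its real part is a Poisson
integral in the upper half-plane, evaluated at $f_t(P)$. The boundary value at
$f_t(Q)$, $Q\in O_0$, is at most
$C+\big|\log|\zeta(Q)-\zeta(T)|\big|+\big|\log|\zeta(Q)-\zeta(T')|\big|$ in
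absolute value. For an arc $I\subset O_0$, let $u_I(P)$ be the mean over $t$ of the
harmonic measure of $f_t(I)$ seen from $f_t(P)$. By Jensen's inequality, it suffices
to show that $u_I(P)\le C|\zeta(I)|$.

By \eqref{fay}, $\pi u_I$ is the imaginary part of a normalized abelian integral of
the third kind. So $u_I$ is positive and harmonic, equals $\mathbf 1_I$ on $O_0$,
and is constant with zero flux on each other oval. Its mean on $|\zeta|=\sqrt r$ is
therefore $|\zeta(I)|/2\pi$. Harnack's inequality gives the bound on this circle.
Because the fluxes vanish, the maximum principle gives it on the part of $\Sigma^+$
inside the circle.
\end{proof}

\subsection{The limit}

Let $\mathbf s=(s^1,s^2,\dots)$ be independent uniform points of $\Delta$,
independent of the weights. Consider the joint law of $\mathbf s$, the weights, and
the increments of the waves of slopes $s^1,s^2,\dots$. By Lemma~\ref{bounds}, these
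laws converge along a subsequence of $d\to\infty$. Moments converge too, as long as
the slopes involved are restricted to compact sets. We may also assume that
$c_d\to c$ and $\bar\sigma_d\to\bar\sigma$. Put $b=\nabla\sigma+c$.

From now on $K$ denotes the limiting field. It is bounded, stationary and
independent of $\mathbf s$, and it carries waves $\psi^a$ with stationary increments.
The function $\bar\sigma-\sigma$ is affine, and by \eqref{corner},
\begin{equation}\label{corner2}
\bar\sigma(e_i)=\E\,\sigma_K(e_i)\,.
\end{equation}

\begin{Proposition}\label{upper}
We have $\E\,\sigma_K\le\bar\sigma$.
\end{Proposition}

\begin{proof}
We work first in degree $d$. The ergodic Gibbs measure of slope $s=s(P)$ has
specific entropy plus mean logarithmic weight equal to minus the surface tension
\cite{KOS,Sh}. By the local formula of \cite[Theorems 3 and 4]{BCT} and the identity
\cite[Proposition 2.10]{Fay}, it gives the edge of type $i$ at $n$ the probability
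$$
p^0_i(n)\pm\pi^{-1}\,y(P)\cdot
\big(\nabla w(t_{n+e_i+e_j})-\nabla w(t_{n+e_i+e_k})\big)\,.
$$
Here $p_i^0(n)$ depends only on $P$, $T^j_{n_j}$ and $T^k_{n_k}$. It is the mean of
the probability over $t_0$, so it lies in $[0,1]$.

Let $S_L(s)\in\Delta$ be the average over $\Lambda_L$ of the three probabilities.
Then $\E S_L(s)=s$, and $p^0$ contributes $s+O(1/L)$. The other term telescopes
along lines in the direction $e_j-e_k$. By Proposition~\ref{slow}, if
$\int\chi\,ds=0$ then
\begin{equation}\label{conc}
\lim_{L\to\infty}\ \sup_d\ \E\Big|\int\chi(s)\,\big(S_L(s)-s\big)\,ds\Big|=0\,.
\end{equation}
The condition on $\chi$ can be dropped. Indeed, let $\chi_i$ be a probability density
supported where $s_i>1-\varepsilon$. The $i$th coordinate of $\int\chi_iS_L\,ds$ is
at most $1$ and has mean greater than $1-\varepsilon$, so it is within $2\varepsilon$
of its mean in $L^1$. Now subtract a multiple of $\chi_i$ from $\chi$.

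Let $B$ be any function of the weights in $\Lambda_L$ with finitely many values.
Subadditivity of entropy and the Gibbs inequality in $\Lambda_L$ give
$$
-\bar\sigma_d(s)\le\E\big(F_L(B)-B\cdot S_L(s)\big)\,.
$$
Integrate this against a smooth probability density $\chi$ with mean $\bar s$,
choosing $B$ in a finite set $\mathcal B$ so as to maximize $B\cdot\bar s-F_L(B)$.
Let $d\to\infty$ and then $L\to\infty$. By \eqref{conc},
$$
\E\max_{B\in\mathcal B}\big(B\cdot\bar s-F(B)\big)\le\int\chi\,\bar\sigma\,ds\,.
$$
Finally, let $\mathcal B$ increase to a dense set and let $\chi$ shrink to a point.
\end{proof}

Let $S^a$ and $B^a$ be the spatial averages of $(h_1,h_2,h_3)$ and $\nabla\ell$ for
the wave $\psi^a$. We normalize all gradients so that their second coordinate is zero.
Proposition~\ref{osc}, applied to each ergodic component, and \eqref{means} give
\begin{equation}\label{graph}
B^a\in\partial\sigma_K(S^a)\,,\qquad\E(S^a\,|\,\mathbf s)=s^a\,,\qquad
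\E(B^a\,|\,\mathbf s)=b(s^a)\,.
\end{equation}

\begin{Proposition}\label{Ss}
Almost surely, $S^a=s^a$.
\end{Proposition}

\begin{proof}
We claim that, for all $a$ and $a'$,
\begin{equation}\label{divcurl}
\E(B^a\cdot S^{a'}\,|\,\mathbf s)=b(s^a)\cdot s^{a'}.
\end{equation}
In degree $d$, interpolate $H^{a'}$ and $\ell^a$ linearly on the triangular lattice
of mesh $L$. By \eqref{incr}, $\ell^a$ is the sum of $b_d(s^a)\cdot n$ and a periodic
function, and $H^{a'}$ has periodic increments. By Stokes' formula, the mean Jacobian
of the pair equals the Jacobian of the mean gradients. In the basis $e_2-e_1$,
$e_3-e_2$, the latter is $b_d(s^a)\cdot s^{a'}$. Letting $d\to\infty$ and then
$L\to\infty$ gives \eqref{divcurl}.

Put $\rho_a=\E(\sigma_K(S^a)\,|\,\mathbf s)$. By \eqref{graph} and \eqref{divcurl},
$$
\rho_{a'}-\rho_a\ge b(s^a)\cdot(s^{a'}-s^a)\,.
$$
So the $\rho_a$ are the values at $s^a$ of a convex function $\rho$ on $\Delta^\circ$
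that has the subgradients $b(s^a)$ on this dense set. Hence $\rho-\sigma$ is affine.
If $s^a\to e_i$, then $S^a\in\Delta$ tends to $e_i$ in conditional probability by
\eqref{graph}, so $\rho_a\to\E\,\sigma_K(e_i)$. By \eqref{corner2}, $\rho=\bar\sigma$.

The nonnegative random variable $\sigma_K(s^a)-\sigma_K(S^a)-B^a\cdot(s^a-S^a)$
therefore has conditional mean $(\E\,\sigma_K-\bar\sigma)(s^a)$. By
Proposition~\ref{upper} it vanishes. Strict convexity of $\sigma_K$ gives $S^a=s^a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $e$ be $e_2-e_1$ or $e_3-e_2$. Denote by $\delta_L$ the increment along the vector
$Le$, divided by $L$. In degree $d$, for slopes in a compact set, \eqref{incr},
Lemma~\ref{bounds} and the choice of the sequences $T^i_m$ give
\begin{equation}\label{dL}
\delta_L(\ell+i\pi H)-\E\,\delta_L(\ell+i\pi H)=\delta_Lg_P+O(1/L)\,.
\end{equation}
Let $w_m$ be the Fourier coefficients of $w$. By analytic continuation,
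$$
\log\theta(t+A(P))=\sum_mw_m\,e^{-2\pi m\cdot y(P)}\,e^{2\pi i\,m\cdot(t+\alpha(P))}.
$$
So the Fourier coefficients of $\Im g_P$ have absolute value
$|w_m\sinh(2\pi m\cdot y)|$, and those of
$$
r_P(t)=\Re g_P(t)-w(t+\alpha(P))+w(t)
$$
have absolute value $|w_m|(\cosh(2\pi m\cdot y)-1)$, which is no larger. For fixed
shifts of the sequences $T^i_m$, the operator $\delta_L$ is a Fourier multiplier. Hence
$$
\E\,|\delta_Lr_P|^2\le\E\,|\delta_L\Im g_P|^2.
$$
Let $d\to\infty$ and then $L\to\infty$. By \eqref{dL} and Proposition~\ref{Ss}, the
integral of the right side over any compact set of slopes tends to zero.

Now let $\int\chi\,ds=0$, and consider $\int\chi\,(\delta_L\ell-b_d\cdot e)\,ds$. In
$\Re g_P$, the term $w(t)$ integrates to zero, the term $w(t+\alpha(P))$ is controlled
by Proposition~\ref{slow}, and $r_P$ has just been estimated. So this integral tends to
zero in $L^1$ in the same double limit. By Lemma~\ref{bounds}, it does so in $L^2$ as
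well. Writing its square by means of the two slopes $s^1$ and $s^2$, we obtain
$$
\E\prod_{a=1,2}\chi(s^a)\,\big(B^a-b(s^a)\big)\cdot e=0\,.
$$
The slopes are independent of $K$, so $\sigma_K$ is almost surely differentiable at
$s^a$. By \eqref{graph} and Proposition~\ref{Ss}, $B^a=\nabla\sigma_K(s^a)$. The last
equality becomes
$$
\E\Big(\int\chi\;\partial_e(\sigma_K-\sigma)\,ds\Big)^2=0\,.
$$
This holds for both vectors $e$ and all $\chi$ of integral zero. Therefore
$\sigma_K-\sigma$ is almost surely affine. Pass to a typical ergodic component of $K$,
and remove the affine function by multiplying $K_1,K_2,K_3$ by constants.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} M.~Akcoglu and U.~Krengel,
\emph{Ergodic theorems for superadditive processes},
J. Reine Angew. Math. \textbf{323} (1981).

\bibitem{Ba} W.~Banaszczyk,
\emph{New bounds in some transference theorems in the geometry of numbers},
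Math. Ann. \textbf{296} (1993).

\bibitem{BBS} A.~Bobenko, N.~Bobenko and Yu.~Suris,
\emph{Dimers and M-curves}, arXiv:2402.08798.

\bibitem{BCT} C.~Boutillier, D.~Cimasoni and B.~de Tili\`ere,
\emph{Minimal bipartite dimers and higher genus Harnack curves},
arXiv:2112.12622.

\bibitem{BH} P.~Br\"and\'en and J.~Huh,
\emph{Lorentzian polynomials}, Ann. of Math. \textbf{192} (2020).

\bibitem{BLP} P.~Br\"and\'en, J.~Leake and I.~Pak,
\emph{Lower bounds for contingency tables via Lorentzian polynomials},
arXiv:2008.05907.

\bibitem{CK} R.~Carmona and S.~Kotani,
\emph{Inverse spectral theory for random Jacobi matrices},
J. Stat. Phys. \textbf{46} (1987).

\bibitem{CKP} H.~Cohn, R.~Kenyon and J.~Propp,
\emph{A variational principle for domino tilings},
J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem{Fay} J.~Fay, \emph{Theta functions on Riemann surfaces},
Lecture Notes in Math. \textbf{352}, Springer, 1973.

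\bibitem{FM} T.~Feder and M.~Mihail, \emph{Balanced matroids},
Proc. 24th ACM STOC, 1992.

\bibitem{Fi} A.~Figalli,
\emph{The Monge--Amp\`ere equation and its applications}, EMS, 2017.

\bibitem{Fo} V.~Fock,
\emph{Inverse spectral problem for GK integrable system}, arXiv:1503.00289.

\bibitem{GaK} F.~Gantmacher and M.~Krein,
\emph{Oscillation matrices and kernels and small vibrations of mechanical
systems}, AMS Chelsea, 2002.

\bibitem{GK} A.~Goncharov and R.~Kenyon,
\emph{Dimers and cluster integrable systems},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013).

\bibitem{KO} R.~Kenyon and A.~Okounkov,
\emph{Planar dimers and Harnack curves},
Duke Math. J. \textbf{131} (2006), arXiv:math/0311062.

\bibitem{KO2} R.~Kenyon and A.~Okounkov,
\emph{Limit shapes and the complex Burgers equation},
Acta Math. \textbf{199} (2007).

\bibitem{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield,
\emph{Dimers and amoebae}, Ann. of Math. \textbf{163} (2006).

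\bibitem{Kr} I.~Krichever,
\emph{Two-dimensional periodic difference operators and algebraic geometry},
Soviet Math. Dokl. \textbf{32} (1985).

\bibitem{Ly} R.~Lyons, \emph{Determinantal probability measures},
Publ. Math. IH\'ES \textbf{98} (2003).

\bibitem{MR} G.~Mikhalkin and H.~Rullg{\aa}rd,
\emph{Amoebas of maximal area}, Int. Math. Res. Not. (2001).

\bibitem{Ol} J.~A.~Olarte,
\emph{The moduli space of Harnack curves in toric surfaces},
arXiv:1706.02399.

\bibitem{Sh} S.~Sheffield, \emph{Random surfaces},
Ast\'erisque \textbf{304} (2005).

\bibitem{Sp} D.~Speyer,
\emph{Variations on a theme of Kasteleyn, with application to the totally
nonnegative Grassmannian}, Electron. J. Combin. \textbf{23} (2016).

\end{thebibliography}

\end{document}
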